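\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\bra}{\langle}
\newcommand{\cet}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\w}{\mathsf w}
\newcommand{\ee}{\mathsf e}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\proofbox}{\hfill$\Box$\smallskip}
\newcommand{\sub}[1]{\smallskip\noindent{\bf #1}}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
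\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Dirac operators without chirality or self-adjointness]
{Inverse Problems for Dirac Operators without Chirality or Self-Adjointness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
{\it Let $D$ be a Dirac-type operator with an arbitrary smooth matrix
potential on a compact Riemannian manifold of dimension at least two. We prove
that the Cauchy data of the hyperbolic Dirac equation on the boundary determine
the manifold, the bundle and $D$. No chirality operator, no self-adjointness
and no condition on the geodesics is needed. Data on any open part of the
boundary, over the shortest possible time, are enough if they are given in both
time directions. One direction is enough if $D$ is symmetric or has a chirality
operator. The same proof shows that the partial hyperbolic
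Dirichlet-to-Neumann map determines an arbitrary non-symmetric operator of
Laplace type in sharp time. The main tool is a Gaussian estimate for the heat
flow in complex time. It replaces the computation of norms in the boundary
control method.}

\section{Introduction}

Many hyperbolic inverse problems can be solved on an arbitrary compact
Riemannian manifold by the boundary control method \cite{Be,BK,KKL}. The method
rests on Tataru's unique continuation theorem \cite{Ta} and on the fact that
the boundary data determine the norms of waves. The second ingredient needs a
symmetric operator. Without symmetry the data give only the pairings of waves
with waves of the adjoint equation, and these do not show whether a sequence of
waves converges.

Kurylev and Lassas \cite{KL} brought the method to Dirac bundles. They proved
that the Cauchy data of the hyperbolic Dirac equation, on the whole boundary and
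for all positive times, determine the manifold, the bundle and the operator.
They assumed that the potential is Hermitian and that a chirality operator
anticommutes with the perturbed Dirac operator. This excludes, for example,
absorbing media, electrostatic potentials and the Weyl operator in dimension
three. In this paper we remove both assumptions, and we also treat partial data
and finite time.

The closest later results concern symmetric operators. Kurylev, Oksanen and
Paternain \cite{KOP} determined a symmetric operator of Laplace type from
partial data in sharp time. Quan and Uhlmann \cite{QU} determined a Dirac
bundle over a closed manifold from interior data. For non-symmetric operators
in dimension one see \cite{AB}. In higher dimensions the uniqueness theorems
known to us need a geometric hypothesis, such as the control condition of
\cite{BLR} or a convex foliation, see \cite{KL97,KL00,Es,KKLO}. This obstacle is
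pointed out in \cite[Section 1]{KOP}, and it is present already for a scalar
complex potential. At a fixed frequency, Valero \cite{Va} treats Dirac operators
under analyticity assumptions, and the preprints \cite{O1,O2} treat smooth
metrics and unitary connections in dimension at least three.

\sub{1.1.\ Formulation of the problem.}
Let $D$ be a Dirac-type operator on a bundle $V$ over a compact manifold $(M,g)$
with boundary. We observe solutions of
\begin{equation}\label{dirac}
(i\p_t+D)u=0,\qquad u|_{t=0}=0,
\end{equation}
on an open set $\Sigma\subset\p M$ for a time $2T$, and ask whether these
observations determine $(M,g)$, $V$ and $D$. We ask the same question for the
equation $(\p_t^2+P)u=0$, where $P$ is of Laplace type.

Suppose that two operators have the same data and agree on one side of a
hypersurface. Formally there is a transfer operator $J$ that sends each wave of
the first equation to the wave of the second equation with the same data. In
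the symmetric case $J$ is unitary. In general we know at first only that $J$
grows at most exponentially with the frequency. We show that if $J\phi$ is
exponentially large, then its largest part lies strictly deeper in the unknown
region than $\phi$. The same is true of $J^*$. These two statements are
incompatible, so the rate of growth can be lowered. By iteration $J$ is a
distribution, and then it is easily seen to be a gauge transformation.

Several ingredients come from earlier work. The idea of building a transfer
operator from a kernel that solves one equation in each variable is taken from
\cite{O1}, although the estimates there are of a different kind. Gaussian
regularization in time as a source of control estimates goes back to Robbiano
\cite{Ro}, see also \cite{LL}. Our Gaussian weight and change of variables are
those used for Hardy's uncertainty principle by Escauriaza, Kenig, Ponce and
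Vega \cite{EKPV}. An exterior cap is attached to the manifold as in
\cite{LU,O1}.

The paper is arranged as follows. Section 2 contains the definitions and the
main results. Section 3 collects facts on the wave and heat equations. In
Section 4 we prove the Gaussian estimates. In Section 5 we construct $J$ and
prove a local uniqueness theorem. The global theorems are proved in Section 6,
and data in one time direction are treated in Section 7. Section 8 gives an
application in $\R^3$.

\section{Definitions and main results}

\sub{2.1.\ Definitions.}
Throughout, $(M,g)$ is a smooth, compact, connected Riemannian manifold of
dimension $n\ge2$ with non-empty boundary, and $N$ is the interior unit normal.
A Dirac bundle is a Hermitian bundle $V$ over $M$ with a skew-Hermitian Clifford
action $\gamma$, $\gamma(v)^2=-|v|^2$, and a compatible connection $\nabla$. A
{\it Dirac-type operator} is
\[
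D=\sum_{j=1}^n\gamma(e_j)\nabla_{e_j}+Q,
\]
where $(e_j)$ is a local orthonormal frame and $Q$ is {\it any} smooth
endomorphism of $V$. A {\it chirality operator} for $D$ is a fiberwise unitary
involution $F$ with $FD+DF=0$. We do not assume that one exists.

An operator $P$ on a complex vector bundle is of {\it Laplace type} if its
principal symbol is $|\xi|_g^2I$. Examples are $D^2$ and the scalar operator
$-\Delta_g+Y+q$ with a complex vector field $Y$ and a complex function $q$.
There are a unique connection $\nabla^P$ and a unique endomorphism $q$ with
$P=-\operatorname{tr}_g(\nabla^P)^2+q$, see \cite[Prop.~2.5]{BGV}. Hence a bundle
isomorphism that intertwines two operators of Laplace type covers an isometry
and is parallel for their connections.

\sub{2.2.\ Local boundary conditions.}
Split $V|_{\p M}=W_+\oplus W_-$, where $W_\pm=\ker(\gamma(N)\mp i)$, and write
$u=u_++u_-$. Fix smooth fiberwise contractions $B^\pm:W_\mp\to W_\pm$. We use the
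boundary conditions
\begin{equation}\label{bc}
u_+=B^+u_-\quad\hbox{for }t>0,\qquad u_-=B^-u_+\quad\hbox{for }t<0.
\end{equation}
The absorbing choice $B^\pm=0$ is always possible. If $B^+$ is unitary, no energy
crosses the boundary. The local condition used in \cite{KL} is of this kind.

\sub{2.3.\ Boundary data for inverse problems.}
Let $\Sigma\subset\p M$ be open and non-empty, let $0<T\le\infty$, and put
$\rad(M,\Sigma)=\max_{x\in M}\operatorname{dist}(x,\Sigma)$.

\begin{definition}{\rm
The forward and backward Cauchy data sets $\cC^\pm(D)$ consist of the
restrictions to $\Sigma\times\{0<\pm t<2T\}$ of all smooth solutions of
(\ref{dirac}) in $M\times\{0\le\pm t<2T\}$ that vanish near $t=0$ and satisfy
(\ref{bc}) outside a compact subset of $\Sigma$.}
\end{definition}

If $\Sigma=\p M$, these sets do not depend on $B^\pm$, and we take $B^\pm=0$. If
also $T=\infty$, then $\cC^+(D)$ is the Cauchy data set of \cite{KL}.

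\begin{definition}{\rm
Given two such systems, a {\it boundary isomorphism} is a unitary bundle
isomorphism $K:V_1|_{\Sigma_1}\to V_2|_{\Sigma_2}$ that covers an isometry
$\kappa:\Sigma_1\to\Sigma_2$ and intertwines $\gamma(N)$ and $B^\pm$.}
\end{definition}

The boundary conditions outside $\Sigma$ are not assumed to be known.

\sub{2.4.\ Main results.}

\begin{theorem}\label{mainD}
Let $D_1,D_2$ be Dirac-type operators on $V_1\to M_1$ and $V_2\to M_2$, and let
$T>\rad(M_j,\Sigma_j)$ for $j=1,2$. Assume that a boundary isomorphism $K$
satisfies
\[
K\cC^+(D_1)=\cC^+(D_2),\qquad K\cC^-(D_1)=\cC^-(D_2).
\]
Then there is a bundle isomorphism $L:V_1\to V_2$ that covers an isometry
$\psi:M_1\to M_2$, equals $K$ over $\Sigma_1$, and satisfies $LD_1=D_2L$. In
particular, $L$ intertwines the Clifford actions.
\end{theorem}

In many cases the backward data are redundant. In the next statement only $B^+$
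is given.

\begin{corollary}\label{forward}
The conclusion of Theorem \ref{mainD} follows from $K\cC^+(D_1)=\cC^+(D_2)$ alone
in each of the following cases.
\begin{itemize}
\item[(a)] $Q_1$ and $Q_2$ are Hermitian. Then $L$ is unitary.
\item[(b)] $D_1,D_2$ have chirality operators with $KF_1=F_2K$. Then $LF_1=F_2L$.
\item[(c)] $T=\infty$, and either $\Sigma_j=\p M_j$ for $j=1,2$, or both $B_j^+$ are
unitary and define elliptic boundary conditions.
\end{itemize}
\end{corollary}

The main uniqueness theorem of Kurylev and Lassas \cite[Thm.~2.9]{KL} assumes
(a), (b) and the first alternative of (c) together. Here any one of the three
suffices.

For $P$ of Laplace type and $f\in C_0^\infty(\Sigma\times(0,2T),V)$, let $u$ solve
$(\p_t^2+P)u=0$ with $u|_{\p M}=f$ and zero initial data. Put
$\Lambda_Pf=\nabla^P_Nu|_{\Sigma\times(0,2T)}$. The next theorem removes the
symmetry assumptions from \cite[Thm.~1.1]{KOP}.

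\begin{theorem}\label{mainL}
Let $P_1,P_2$ be arbitrary operators of Laplace type on $V_1\to M_1$ and
$V_2\to M_2$, and let $T>\rad(M_j,\Sigma_j)$ for $j=1,2$. Assume that a bundle
isomorphism $K:V_1|_{\Sigma_1}\to V_2|_{\Sigma_2}$ satisfies
$K\Lambda_{P_1}=\Lambda_{P_2}K$. Then $K$ extends to a bundle isomorphism
$L:V_1\to V_2$ that covers an isometry and satisfies $LP_1=P_2L$.
\end{theorem}

\begin{remark}{\rm
The bound on $T$ is sharp. If $T<\rad(M,\Sigma)$, a change of the potential near
a point farthest from $\Sigma$ is invisible, by finite speed of propagation.

One case remains open. We do not know whether $\cC^+(D)$ alone suffices in
Theorem \ref{mainD} when none of (a)--(c) holds. In dimension one it does not:
for the system $(\p_t+\p_r)u_+=q(r)u_-$, $(\p_t-\p_r)u_-=0$ on $[0,1]$, with
$\Sigma=\{0\}$ and $B^+=0$, every forward solution has $u_-=0$ and is independent
of $q$. Note also that our proof gives uniqueness, but no reconstruction
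procedure.}
\end{remark}

\section{Wave equation, heat flow and unique continuation}

\sub{3.1.\ Basic properties.}
The Dirac equation is symmetric hyperbolic and the boundary is
non-characteristic. The conditions (\ref{bc}) are maximally dissipative in the
respective time directions. Hence the initial boundary value problems are well
posed, smooth data that vanish near $\p M\times\{0\}$ give smooth solutions, and
waves travel with speed at most one \cite{LP,RM}. The same holds for
$\p_t^2+P$ with the Dirichlet condition. Solutions of the Dirac equation also
satisfy $(\p_t^2+D^2)u=0$.

\sub{3.2.\ Unique continuation.}
We use Tataru's theorem \cite{Ta} in its version for systems with scalar
principal part \cite{EINT}, compare \cite[Section 2.3]{KOP}. It allows arbitrary
smooth time-independent lower order terms.

\begin{theorem}\label{UC}
Let $P$ be of Laplace type on a manifold without boundary, and let $u$ be a
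distribution solution of $(\p_t^2+P)u=0$ for $t_1<t<t_2$. Suppose that $u$
vanishes near $\{x\}\times(t_1,t_2)$. If $x$ is joined to $x'$ by a path of length
$l$, then $u$ vanishes near $\{x'\}\times(t_1+l,t_2-l)$.
\end{theorem}

The set on which $u$ is shown to vanish depends only on the geometry and on the
set where $u$ is known to vanish. So the theorem applies to a kernel in each of
its variables.

\sub{3.3.\ The model cylinder.}
Let $S$ be a closed manifold with a fixed density and a fixed Hermitian bundle,
and let $X=\R\times S$. A {\it model operator} is
\[
P=-\p_r^2+A(r),
\]
where $A(r)$ is of Laplace type on $S$ for some metric depending on $r$, is smooth
in $r$, and is constant for large positive and for large negative $r$. The
adjoint $P^*$ is again a model operator. We write $|\cdot|$ for the norm of
$L^2(S)$ and $\|\cdot\|$ for that of $L^2(X)$, and $1_-$ for the indicator function
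of $X_-=\{r<0\}$. Split $A=A^0+A^1$, where $A^0(r)$ is self-adjoint, the form
$\mathfrak a[v]=\bra A^0v,v\cet$ is uniformly equivalent to $\|v\|^2_{H^1(S)}$, and
\begin{equation}\label{form}
|\bra(\p_rA^0)v,v\cet|+|A^1v|^2\le C\mathfrak a[v].
\end{equation}

Let $U(t)\phi$ solve $(\p_t^2+P)u=0$ with $u(0)=\phi$, $\p_tu(0)=0$. Then
$\|U(t)\|\le Ce^{C|t|}$, the operator $U(t)$ moves supports in $r$ by at most $|t|$,
and $2U(t)U(s)=U(t+s)+U(t-s)$. For complex $h$ we always write
\[
\nu=\re h>0,\qquad\sigma=\sigma(h)=\re\frac1{4h}=\frac{\nu}{4|h|^2}.
\]
The heat semigroup is given by the transmutation formula
\begin{equation}\label{trans}
e^{-hP}=\int_\R G_h(t)U(t)\,dt,\qquad G_h(t)=(4\pi h)^{-1/2}e^{-t^2/4h}.
\end{equation}
Suppose that $\nu\le1$ and $|h|^2\le C'\nu$, so that $\sigma$ is bounded below.
Since $|G_h(t)|=|4\pi h|^{-1/2}e^{-\sigma t^2}$,
\begin{equation}\label{tail}
\int_{|t|>t_1}|G_h(t)|\,\|U(t)\|\,dt\le C(|h|/\nu)^{1/2}e^{-\sigma t_1^2/2},
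\qquad t_1\ge0.
\end{equation}
If $\phi$ is supported in $\{r\ge a\}$ and $x=a-r$, then $x\le|t|$ on the support of
$U(t)\phi$. Hence
\begin{equation}\label{gauss}
\|e^{\sigma\min(x_+,1)^2}e^{-hP}\phi\|\le C\nu^{-1/2}\|\phi\|.
\end{equation}

A {\it heat solution} is an $L^2(X)$-valued function $u(h)$, holomorphic in a
vertical strip, with $\p_hu+Pu=0$. It also solves the elliptic equation
$(-\p_\nu^2-\p_{\im h}^2+\p_\nu+P)u=0$. By interior regularity, for $\nu\le1/2$,
\begin{equation}\label{reg}
|u(h,r)|+|\p_ru(h,r)|\le\nu^{-C}\|u\|_{L^2(\{|h'-h|+|r'-r|<\nu^2\}\times S)}.
\end{equation}
All weights used below change by a bounded factor on these neighborhoods. Thus
we may pass between $L^2$ bounds and pointwise bounds at the cost of a power of
$1/\nu$.

\section{Gaussian estimates and controllability}

\sub{4.1.\ A maximum principle.}
Fix $a\in\R$ and $\beta,\nu_0>0$. For a heat solution $u$ put
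\[
x=a-r,\quad\alpha=\arg h,\quad Z=\frac{x}{\beta|h|},\quad\tau=\beta^2\nu,
\quad E=\beta^2\nu_0,\quad\w=e^{\sigma x^2}|u(h,r)|.
\]
Then $\sigma x^2=\tau Z^2/4$. We show that $\log\w$ behaves almost like a
subharmonic function of $\zeta=Ze^{i\alpha}$. For $1\le\Lambda\le\infty$ we use the
harmonic function
\[
\Theta=\frac12\re\frac{\zeta}{\zeta+\Lambda},\qquad\Theta=0\ \hbox{ if }\Lambda=\infty.
\]
For $Z>0$ it satisfies $0\le\Theta\le\frac12\min(1,Z/\Lambda)$, and $\Theta\ge1/4$
if $Z\ge\Lambda$. Its derivatives of positive order in $(\log Z,\alpha)$ are
$O(\min(1,Z/\Lambda))$. Given $c,\e,b>0$ and $1\le Z_1\le\infty$, let
\begin{align*}
\cO&=\{(h,r):\ |\nu/\nu_0-1|<\e,\ \ c<Z<4Z_1,\ \ x<b\},\\
\cO'&=\cO\cap\big(\{Z<3c\}\cup\{Z>Z_1\}\cup\{x>(1-\e)b\}\big).
\end{align*}

\begin{lemma}\label{max}
For $0<c,\theta\le1/10$ there is $\Lambda_0(c,\theta)$, independent of $P$, with the
following property. Let $\Lambda_0\le\Lambda\le\infty$, $\e\le\theta/10$ and
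$\mu\ge1$. There are $b_0$ and $m$, depending only on
$c,\theta,\Lambda,\e,Z_1,\mu$ and $P$, such that if $b\le b_0$, $\nu_0<1/10$ and
$E\ge m\log(1/\nu_0)$, then every heat solution satisfies
\[
e^{E\Theta}\w\le e^{\theta E}\Big(\sup_{\cO'}e^{E\Theta}\w+e^{-\mu E}\sup_{\cO}\w\Big)
\]
at all points of $\cO$ with $|\nu/\nu_0-1|\le\e/2$.
\end{lemma}

\pf We may assume $\cO\ne\emptyset$. Since $c\beta|h|<x<b\le1$ and $\tau\ge1$, the
quantities $\beta$, $Z$, $\sec\alpha$, $1/x$ are at most $\nu_0^{-C}$ on $\cO$. If $m$
is large, then $E$ is large, $\nu_0$ is small, and factors $\nu_0^{-C}$ are below
$e^{\e E}$.

The function $w=h^{1/2}e^{x^2/4h}u$ has $|w|=|h|^{1/2}\w$ and satisfies
\[
\p_hw+(x/h)\p_xw=\p_x^2w-Aw.
\]
Use $(\nu,\alpha,Z)$ as coordinates, so that $h=\nu+i\nu\tan\alpha$ and
$x=\beta\nu Z\sec\alpha$. On functions holomorphic in $h$ we have
$\p_\alpha=i\nu\sec^2\!\alpha\,\p_h+\tan\alpha\,x\p_x$ and
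$\nu\p_\nu=h\p_h+x\p_x$. Multiplying the equation by $\nu\sec^2\alpha$ and by $h$
gives, respectively,
\begin{gather}
(-i\p_\alpha+Z\p_Z-\tau^{-1}\p_Z^2+\nu\sec^2\!\alpha\,A)w=0,\label{schr}\\
\nu\p_\nu w=\tau^{-1}e^{i\alpha}\cos\alpha\,\p_Z^2w-hAw.\label{par}
\end{gather}
We note that $\nu\sec^2\alpha=x^2/(\tau Z^2)\le x$ on $\cO$. Put
\[
\varphi=\Theta+\theta\alpha^2/10+kx,\qquad\omega=x\sec^2\alpha.
\]
The large number $k$ is chosen in Step 3, and then $b_0$ is chosen so that
$kb_0\le\min(c^2,\theta)/20$. Let $\chi$ be the product of a cut-off in $Z$ and a
cut-off in $x/b$, such that $\chi=1$ near $\cO\setminus\cO'$ and $\chi=0$ near the
sets $Z=c$, $Z=4Z_1$, $x=b$. For $|\nu/\nu_0-1|\le0.9\e$ define
\[
v=\chi e^{\tau\varphi}w,\qquad I(\nu)=\iint\omega|v|^2\,d\alpha\,dZ,\qquad
I_1(\nu)=\iint\nu\omega\,\mathfrak a[v]\,d\alpha\,dZ.
\]
Here $v$ has compact support in $(\alpha,Z)$. By (\ref{reg}), every integral below
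that contains a derivative of $\chi$ is bounded by a quantity of the form
$\mathcal B=\nu_0^{-C}\sup_{\cO'}(e^{\tau\varphi}\w)^2$. The constant $C_1\ge1$ below
depends only on $P$.

\smallskip
{\it Step 1: $k\tau I\le C_1I_1+\mathcal B$.} Put $p=Z+2\varphi_Z$. Conjugating the
operator in (\ref{schr}) by $e^{\tau\varphi}$ gives
$\mathcal S+\mathcal T+\nu\sec^2\!\alpha\,A^1$, where
\begin{align*}
\mathcal S&=-i\p_\alpha-\tau^{-1}\p_Z^2+\nu\sec^2\!\alpha\,A^0
-\tau(Z\varphi_Z+\varphi_Z^2)-\tfrac12,\\
\mathcal T&=p\p_Z+\tfrac12p_Z+i\tau\varphi_\alpha
\end{align*}
are symmetric and skew-symmetric for $d\alpha\,dZ$. Therefore
$\iint|(\mathcal S+\mathcal T)v|^2$ is at least
\begin{align*}
\iint\bra[\mathcal S,\mathcal T]v,v\cet=\iint\Big\{&2\tau^{-1}p_Z|v_Z|^2
+4\varphi_{\alpha Z}\im\bra v_Z,v\cet
-p\,\nu\sec^2\!\alpha\,\bra(\p_ZA^0)v,v\cet\\
&+\big(\tau\varphi_{\alpha\alpha}+\tau p(\varphi_Z+p\varphi_{ZZ})
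-\tau^{-1}\varphi_{ZZZZ}\big)|v|^2\Big\}.
\end{align*}
We have $\varphi_Z=\Theta_Z+kx/Z$, $\varphi_{ZZ}=\Theta_{ZZ}$,
$\varphi_{\alpha Z}=\Theta_{\alpha Z}+(kx/Z)\tan\alpha$, and
\[
|\Theta_Z|+|\Theta_{\alpha Z}|+Z|\Theta_{ZZ}|\le C/\Lambda
\]
with an absolute constant. For $\Lambda_0$ large, $|\varphi_Z|\le c/4$ and
$p_Z\ge1/2$. So the first two terms in the integral add up to at least
$-4\tau\varphi_{\alpha Z}^2|v|^2$, and
\[
4\varphi_{\alpha Z}^2\le C/\Lambda^2+8k^2x\omega/c^2\le C/\Lambda^2+k\omega.
\]
Since $\Theta$ is harmonic and $(\p_\alpha^2+(Z\p_Z)^2)x=2\omega$,
\begin{align*}
\varphi_{\alpha\alpha}+p(\varphi_Z+p\varphi_{ZZ})
&=(\p_\alpha^2+(Z\p_Z)^2)\varphi+2\varphi_Z^2
+4(Z\varphi_Z+\varphi_Z^2)\varphi_{ZZ}\\
&\ge\theta/5+2k\omega-C/\Lambda.
\end{align*}
For $\Lambda_0$ and $E$ large, $\theta/5$ absorbs the terms $C/\Lambda$, $C/\Lambda^2$
and $\tau^{-2}\varphi_{ZZZZ}$. As $\p_Z=(x/Z)\p_x$ and $0<p\le2Z$, the term with
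$\p_ZA^0$ is at most $C\nu\omega\,\mathfrak a[v]$ in absolute value, by
(\ref{form}). Thus
\[
\iint|(\mathcal S+\mathcal T)v|^2\ge k\tau I-CI_1.
\]
By (\ref{schr}) the left side is at most
$2\iint\nu^2\sec^4\!\alpha\,|A^1v|^2+\mathcal B\le CI_1+\mathcal B$.

\smallskip
{\it Step 2: $\nu I'\le-I_1+C_1\tau I+\mathcal B$.} Write $I=\iint\Xi|w|^2$ with
$\Xi=\omega\chi^2e^{2\tau\varphi}$, differentiate, and use (\ref{par}). An integration
by parts gives
\[
\re\iint\Xi\,\tau^{-1}e^{i\alpha}\cos\alpha\,\bra w_{ZZ},w\cet
\le\frac1{4\tau}\iint\frac{\Xi_Z^2}{\Xi}|w|^2.
\]
Also, by (\ref{form}) and $\nu\sec^2\alpha\le1$,
\[
-\re\bra hAw,w\cet\le-\nu\mathfrak a[w]+C\nu\sec\alpha\,\mathfrak a[w]^{1/2}|w|
\le-\tfrac12\nu\mathfrak a[w]+C|w|^2.
\]
Apart from the terms with derivatives of $\chi$, we have
$\Xi_Z/\Xi=1/Z+2\tau\varphi_Z$ and $\nu\Xi_\nu/\Xi=1+2\tau(\varphi+kx)$. Both are at
most $4\tau$ in absolute value. This proves the claim.

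\smallskip
{\it Step 3.} Choose $k$ so that $k/C_1-C_1\ge20(\mu+1)/\e$. Then
\[
I'\le-20(\mu+1)\e^{-1}\beta^2I+\mathcal B.
\]
Integrate from $\nu=(1-0.9\e)\nu_0$ and use $\tau\varphi\le E$. For
$|\nu/\nu_0-1|\le0.6\e$ we get
\[
I(\nu)\le\mathcal B+\nu_0^{-C}e^{-2\mu E}\sup_\cO\w^2.
\]
By (\ref{reg}) the same bound holds for $(e^{\tau\varphi}\w)^2$ at the points of
$\cO\setminus\cO'$ with $|\nu/\nu_0-1|\le\e/2$. Finally, the values of
$\tau\varphi-E\Theta$ lie in an interval of length $\theta E/2$ that contains $0$. On
$\cO'$ there is nothing to prove.\proofbox

\sub{4.2.\ Controllability of a thin layer.}
The first consequence is that the cost of observing a thin layer is small even
compared with the square of its thickness.

\begin{lemma}\label{obs}
Let $T_1,\delta>0$. For all sufficiently small $\ell>0$, and then for all
sufficiently small $s>0$,
\[
\|e^{-sP}\phi\|_{r<\ell}\le e^{\delta^2\ell^2/s}
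\|U(t)\phi\|_{L^2((-T_1,T_1)\times X_-)}+e^{-20\ell^2/s}\|\phi\|,\qquad\phi\in L^2(X).
\]
\end{lemma}

\pf Denote the norm of $U(t)\phi$ on the right by $\mathcal N$. For a large $k$ put
$\nu_0=k^3s$, $a=k^2\ell$ and $\beta=a/\nu_0$, so that $E=k\ell^2/s$. Apply Lemma
\ref{max} to $u(h)=e^{-(h-\nu_0+s)P}\phi$ with
\[
c=1/10,\quad\theta=k^{-2},\quad\e=k^{-3}/10,\quad\Lambda=Z_1=\infty,\quad\mu=1,
\quad b=a/(1-2\e).
\]
This is allowed when $\ell$ and then $s$ are small.

On $\cO$ we have $|h|\le11\nu_0$ and $\re(h-\nu_0+s)\ge0.9s$. Hence
$\sigma(h-\nu_0+s)\ge c_k/s$ with $c_k>0$ depending only on $k$. By (\ref{trans})
and (\ref{tail}), $\|u(h)\|\le s^{-C}\|\phi\|$. If $\ell$ is small compared with
$T_1$, they also give
\begin{equation}\label{obs1}
\|u(h)\|_{r<0}\le s^{-C}(\mathcal N+e^{-E}\|\phi\|).
\end{equation}
The part $x>(1-\e)b$ of $\cO'$ lies in $r<-\e b$, where (\ref{obs1}) applies. The
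exponent $\sigma x^2$ is at most $(1/4+2\e)E$ on $\cO$, and at most $E/40$ where
$Z<3c$. At $h=\nu_0$, $0\le r\le\ell$ it is at least $(1/4-k^{-2}/2)E$. So for these
$r$ and large $k$,
\[
|u(\nu_0,r)|\le s^{-C}\big(e^{2E/k^2}\mathcal N+e^{-E/5}\|\phi\|\big).
\]
Together with (\ref{obs1}) this proves the lemma, once $2/k<\delta^2$ and
$k>100$.\proofbox

Let $\cW f=\int_{-T_1}^{T_1}U(t)f(t)\,dt$ for $f\in L^2((-T_1,T_1)\times X_-)$. Lemma
\ref{obs} for $P^*$ says that the linear map
\[
\big(e^{\delta^2\ell^2/s}\cW^*\phi,\ e^{-20\ell^2/s}\phi\big)\mapsto
1_{r<\ell}\,e^{-sP^*}\phi
\]
has norm at most $2$. Extend it to the whole product space with the same norm
and take the adjoint. We obtain control operators $F_s$ with
\begin{equation}\label{control}
\|F_s\|\le2e^{\delta^2\ell^2/s},\qquad
\|\cW F_s-e^{-sP}1_{r<\ell}\|\le2e^{-20\ell^2/s}.
\end{equation}

\sub{4.3.\ A one-sided estimate.}
The next lemma is the central step. Let $P_1,P_2$ be two model operators on the
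same bundle. Suppose that a large heat solution for $P_2$ looks, from $X_-$, like
the $P_1$-evolution of a unit vector supported in $r\ge a$. Then the solution is
smaller than its a priori bound up to a depth slightly {\it beyond} $a$.

\begin{lemma}\label{oneside}
There are absolute constants $0<\eta<1/10$ and $t_*\ge10$ with the following
property. Given $P_1,P_2$ and $\mu\ge1$, there are $R_0$ and $m$ such that the
following holds. Let $0<\rho\le R\le R_0$, $|a|\le R$, $\nu_0<1/10$ and
$E=\rho^2/\nu_0\ge m\log(1/\nu_0)$. Let $\phi$ be a unit vector supported in
$r\ge a$, and let $u(h)=e^{-(h-\nu_0/2)P_2}u_0$. Assume that
\begin{itemize}
\item[(a)] $\|u(\nu)\|\le e^{\rho^2/\nu}$ for $\nu_0/2\le\nu\le\nu_0$,
\item[(b)] $\w\le e^{\mu\rho^2/\nu}$ for $0\le x\le4R$, $|\nu/\nu_0-1|<\eta/2$,
$|h|^2\le\nu$,
\item[(c)] $\|U_2(t)u_0-U_1(t)e^{-\nu_0P_1/2}\phi\|_{r<0}\le e^{-10R^2/\nu_0}$ for
$|t|\le t_*R$.
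\end{itemize}
Then
\begin{itemize}
\item[(A)] $\|u(\nu_0)\|_{r<a+\eta\rho}\le e^{(1-\eta)E}$,
\item[(B)] $\w\le e^{2E}$ for $0\le x\le4R$, $\nu=\nu_0$, $|h|^2\le\nu_0$,
\item[(C)] $\|u(\nu_0)\|_{r<a-d}\le e^{3E-d^2/4\nu_0}$ for $0\le d\le R$.
\end{itemize}
\end{lemma}

\pf Put $\beta=\rho/\nu_0$ and fix the absolute constants
\begin{gather*}
\Lambda=\max(\Lambda_0(\tfrac1{10},\tfrac1{100}),20),\qquad Z_1=\Lambda+1,\qquad
\lambda=1/(70Z_1),\\
c=\lambda/10,\qquad\e=\lambda^2/1000,\qquad\eta=\lambda^2/8.
\end{gather*}
We work with $|\nu/\nu_0-1|<\e$ and $|h|^2\le\nu$. The last condition holds on both
sets $\cO$ used below, because there $|h|\le4R/(c\beta)=4Rc^{-1}(\nu_0/E)^{1/2}$.
Powers of $1/\nu_0$ are absorbed by taking $m$ large.

Propagating $u$ from the real time $(1-2\e)\nu_0$ and using (a), (\ref{tail}) and
(\ref{reg}), we get
\begin{equation}\label{apriori}
|u(h,r)|\le e^{(1+3\e)E}\quad\hbox{for all }r.
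\end{equation}
Next integrate (c) against $G_{h-\nu_0/2}$. Since $\sigma(h-\nu_0/2)\ge0.4\sigma(h)$,
\begin{equation}\label{compare}
\|u(h)-e^{-hP_1}\phi\|_{r<0}\le\nu_0^{-C}
\big(e^{-10R^2/\nu_0}+e^{2E-\sigma t_*^2R^2/5}\big).
\end{equation}
Suppose that $3R\le x\le4R$ and $Z\ge c/2$. Then $r\le-2R$,
$\sigma x^2\le16\sigma R^2\le5R^2/\nu_0$ and $\sigma R^2\ge c^2E/320$. Choose $t_*$ so
large that $(t_*^2/5-16)c^2/320\ge2$. Then (\ref{compare}) and (\ref{gauss}) give
\begin{equation}\label{good}
\w\le e^{\e E}\quad\hbox{for }3R\le x\le4R,\ Z\ge c/2.
\end{equation}

{\it Step 1.} Apply Lemma \ref{max} with the above $\Lambda$ and $\e$, with $b=4R$,
and with $(\frac1{10},\frac1{100},\infty,2\mu)$ in place of $(c,\theta,Z_1,\mu)$. Where
$Z<3/10$, (\ref{apriori}) gives $e^{E\Theta}\w\le e^{1.04E}$. On the rest of $\cO'$,
(\ref{good}) gives $e^{E\Theta}\w\le e^{0.6E}$. By (b), $e^{-2\mu E}\sup_\cO\w\le1$.
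Using (\ref{apriori}) directly for $Z\le1/10$, we obtain for $0\le x\le4R$ and
$|\nu/\nu_0-1|\le\e/2$
\begin{equation}\label{step1}
\w\le e^{1.1E},\qquad\hbox{and}\qquad\w\le e^{0.85E}\ \hbox{ if }Z\ge\Lambda.
\end{equation}
This proves (B). Claim (C) follows from (B) in the region $x\le4R$, and from
(\ref{compare}) and (\ref{gauss}) in the region $x>4R$.

{\it Step 2.} Move the center of the Gaussian to $a'=a+2\lambda\rho$, and mark the
corresponding quantities by a prime. Then $0<Z'-Z\le3\lambda$. Apply Lemma
\ref{max} with center $a'$, with the above $c$ and $Z_1$, and with $\Theta=0$,
$\theta=\lambda^2/100$, $b=4R$, and $\e/2$ in place of $\e$. By (\ref{apriori}),
$\w'\le e^{(2+5Z_1^2)E}$ on $\cO$, so we use $2+5Z_1^2$ in place of $\mu$. At points
of $\cO$ with $x\ge0$,
\[
\log\w'-\log\w=\tau(Z'^2-Z^2)/4\le6\lambda Z_1\tau\le E/10.
\]
Consider the three parts of $\cO'$. Where $Z'>Z_1$ we have $Z\ge\Lambda$, so
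$\w'\le e^{0.95E}$ by (\ref{step1}). Where $x'>(1-\e/2)4R$ we have $x\ge3R$ and
$Z\ge c/2$, so $\w'\le e^{0.2E}$ by (\ref{good}). Where $Z'<3c$, (\ref{apriori}) gives
$\log\w'\le(1+3\e+\lambda^2/40)E$. Therefore
\[
\log\w'\le(1+\lambda^2/16)E\quad\hbox{at the points of $\cO$ with }\nu=\nu_0.
\]
Now take $h=\nu_0$ and $-\lambda\rho\le x\le3R$. Then $Z'\ge\lambda$ and
$\sigma x'^2\ge\lambda^2E/4$. If $Z'<4Z_1$, it follows that
$|u|\le e^{(1-3\lambda^2/16)E}$. If $Z'\ge4Z_1$, then $|u|\le e^{0.85E}$ by
(\ref{step1}). For $x>3R$ we use (\ref{compare}). As $\eta\le\lambda$, this proves
(A).\proofbox

\section{The transfer operator}

In this section we prove the following local result.

\begin{theorem}\label{local}
Let $P_j=-\p_r^2+A_j(r)$, $j=1,2$, be model operators on the same bundle. Suppose
that for some $T_0>0$
\begin{equation}\label{data}
1_-U_1(t)1_-=1_-U_2(t)1_-,\qquad|t|\le T_0.
\end{equation}
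Then $A_1(r)=A_2(r)$ for all $r$ near $0$.
\end{theorem}

Condition (\ref{data}) also holds for the ordered pair $(P_2^*,P_1^*)$. In this
section a prime on an operator marks the same construction for that pair. Every
estimate has a primed version.

\sub{5.1.\ Construction.}
The family $H(h)$ below plays the role of $Je^{-hP_1}$.

\begin{proposition}\label{constr}
Let $0<\delta_0\le1/10$. For every sufficiently small $R>0$, with
$\rho_0=\delta_0R$ and $\Pi=1_{[-R,R]}(r)$, there are holomorphic families of bounded
operators $H(h)=H(h)\Pi$ and $H'(h)=H'(h)\Pi$, $\re h>0$, such that for small $\nu>0$
\begin{gather}
H(h+h')=e^{-h'P_2}H(h),\qquad\|H(\nu)\|\le e^{\rho_0^2/\nu},\label{H1}\\
\|1_-(U_2(t)H(\nu)-U_1(t)e^{-\nu P_1}\Pi)\|\le e^{-5R^2/\nu},\qquad|t|\le t_*R,
\label{H2}\\
\|\Pi H(\nu)-(\Pi H'(\nu))^*\|\le e^{-5R^2/\nu},\label{H3}\\
\|1_{r>R}H(\nu)1_{r\le R/2}\|\le1.\label{H4}
\end{gather}
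\end{proposition}

\pf Put $T_1=T_0/4$, $\ell=100t_*R$, $\delta=\rho_0/2\ell$ and $\ee=e^{\ell^2/\nu}$. The
symbol $O(\cdot)$ refers to operator norms as $\nu\to0$. Let $F_s$ be the controls
(\ref{control}) for $P_1$, and define
\[
Y_\nu=\cW_2F_{\nu/2},\qquad H_0(\nu)=e^{-\nu P_2/2}Y_\nu.
\]
Both are $O(\ee^{2\delta^2})$. By (\ref{data}), $1_-U_2(t)\cW_2=1_-U_1(t)\cW_1$ for
$|t|\le3T_1$. Hence (\ref{control}) gives the case $s=0$ of
\begin{equation}\label{Yobs}
1_-U_2(t)e^{-sP_2}Y_\nu=1_-U_1(t)e^{-(s+\nu/2)P_1}1_{r<\ell}+O(\ee^{-40}),
\end{equation}
for $|t|\le3T_1$. Convolving with $G_s$ in $t$, we get (\ref{Yobs}) for $0\le s\le\nu$
and $|t|\le T_1$, provided that $\ell$ is small compared with $T_1$.

Let $\nu\le\nu'\le2\nu$ and $\Delta=e^{-(\nu'-\nu)P_2/2}Y_\nu-Y_{\nu'}$. Then
$\Delta=O(\ee^{2\delta^2})$, and $1_-U_2(t)\Delta=O(\ee^{-20})$ for $|t|\le T_1$ by
(\ref{Yobs}). Lemma \ref{obs} for $P_2$, with $s=\nu'/2$, gives
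\begin{equation}\label{semi}
1_{r<\ell}\big(e^{-(\nu'-\nu)P_2}H_0(\nu)-H_0(\nu')\big)=O(\ee^{-19}).
\end{equation}

Write $\widehat\cW_jf=\int U_j(t)^*f(t)\,dt$, so that $Y_\nu'=\widehat\cW_1F'_{\nu/2}$. By
(\ref{data}), $\bra\cW_jf,\widehat\cW_jf'\cet$ does not depend on $j$. This is the
usual Blagovestchenskii identity. For unit vectors $\phi,\phi'$ supported in
$r<\ell$, put $f=F_{\nu/2}\phi$ and $f'=F'_{\nu/2}\phi'$. Up to errors $O(\ee^{-39})$,
\begin{equation}\label{dual}
\bra H_0(\nu)\phi,\phi'\cet\approx\bra\cW_2f,\widehat\cW_2f'\cet
=\bra\cW_1f,\widehat\cW_1f'\cet\approx\bra\phi,H_0'(\nu)\phi'\cet.
\end{equation}

Next apply Lemma \ref{oneside} to the pair $(P_2^*,P_1^*)$, with $\ell$ in place of
$R$, with $\rho=\rho_0$, $\nu_0=\nu$, and $u_0=Y_\nu'\phi'$, where $\phi'$ is supported
in $[a,\ell]$. Condition (a) is clear and (c) follows from (\ref{Yobs}). Condition
(b) holds with $\mu=2+\delta^{-2}$, because
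$e^{16\ell^2\sigma}\le e^{\delta^{-2}\rho_0^2/\re h}$. By (C) and (\ref{dual}),
\begin{equation}\label{far}
\|1_{[a,\ell]}H_0(\nu)1_{r<a-d}\|\le e^{(3\rho_0^2-d^2/4)/\nu}+O(\ee^{-39}),
\qquad|a|\le\ell,\quad0\le d\le\ell.
\end{equation}
In particular $1_{[\ell/4,\ell]}H_0(\nu)\Pi=O(\ee^{-1/300})$.

We can therefore cut off. Put $\widetilde H(\nu)=1_{r<\ell/2}H_0(\nu)\Pi$. For
$0\le s\le\nu$, (\ref{tail}) shows that $1_{r<\ell/2}e^{-sP_2}1_{r>\ell}$ and
$1_{r\ge\ell/2}e^{-sP_2}1_{r<\ell/4}$ are $O(\ee^{-1/128})$. With (\ref{semi}) this
gives, on all of $X$,
\[
e^{-sP_2}\widetilde H(\nu)-\widetilde H(\nu+s)=O(\ee^{-1/300}),\qquad0\le s\le\nu.
\]
Hence the limit
\[
H(h)=\lim_{k\to\infty}e^{-(h-2^{-k})P_2}\widetilde H(2^{-k})
\]
exists locally uniformly in $\re h>0$, and $H(\nu)=\widetilde H(\nu)+O(\ee^{-1/300})$.
Now (\ref{H1}) is clear. The cut-off at $\ell/2$ is not seen from $X_-$ for
$|t|\le t_*R$, so (\ref{Yobs}) gives (\ref{H2}). Finally, (\ref{dual}) gives
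(\ref{H3}), and (\ref{far}) with $a=R$, $d=R/2$ gives (\ref{H4}).\proofbox

\sub{5.2.\ Removal of the exponential growth.}
Let $\rho_k=(1-\eta/2)^{k/2}\rho_0$. Fix $\delta_0$ so small that $4\sum_k\rho_k\le R/4$,
and put $\mu=3+4\delta_0^{-2}$. Then fix $R$ so small that Proposition \ref{constr}
applies, and that Lemma \ref{oneside} applies with this $\mu$ to both ordered pairs.

\begin{proposition}\label{poly}
For small $\nu$, for $-R\le a\le R/4$ and for $0\le d\le R$,
\[
\|H(\nu)1_{[-R,R/4]}\|\le\nu^{-C},\qquad
\|1_{r<a-d}H(\nu)1_{[a,R/4]}\|\le\nu^{-C}e^{-d^2/4\nu}.
\]
The same holds for $H'$.
\end{proposition}

\pf Put $r_0=R$, $r_1=R/2$, and $r_{k+1}=r_k-4\rho_k$ for $k\ge1$. Then $r_k\ge R/4$.
Let $\Pi_k=1_{[-R,r_k]}$. For a large $m$, call $\nu<1/10$ {\it $k$-admissible} if
$m\nu\log(1/\nu)\le\rho_k^2$. We prove by induction on $k$ that the following holds
for $H$ and $H'$ and all $k$-admissible $\nu$.
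\begin{itemize}
\item[(i)] $\|H(\nu)\Pi_k\|\le e^{\rho_k^2/\nu}$.
\item[(ii)] If $-R\le a\le r_k$ and $\phi$ is a unit vector supported in $[a,r_k]$,
then $u=H(h)\phi$ satisfies $\w\le e^{\mu\rho_k^2/\nu}$ for $0\le x\le4R$, $\re h=\nu$,
$|h|^2\le\nu$.
\end{itemize}
For $k=0$, (i) is (\ref{H1}). It implies $|u(h,r)|\le e^{3\rho_0^2/\nu}$, and (ii)
follows because $\sigma x^2\le4R^2/\nu$.

Suppose that (i) and (ii) hold up to the index $k$, and let $\nu_0$ be
$(k+1)$-admissible. Then every $\nu\le(1+\eta/2)\nu_0$ is $j$-admissible for all
$j\le k$. By (i), (ii) and (\ref{H2}), Lemma \ref{oneside} applies with
$\rho=\rho_j$ to $u=H(h)\phi$ whenever $\phi$ is supported in $[a,r_j]$. The same is
true of $H'$. Conclusion (B) with $j=k$ gives (ii) for $k+1$, since
$2\rho_k^2\le\mu\rho_{k+1}^2$.

To prove (i), put $E=\rho_k^2/\nu_0$. Divide $[-R,r_k]$ into consecutive intervals
$I_1,\dots,I_q$ of length at most $\eta\rho_k$, with $q\le C\nu_0^{-1/2}$. Conclusion
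(A), with $a$ the left end point of $I_i$, gives
\[
\|1_{r\le\sup I_i}H(\nu_0)1_{I_i}\|\le e^{(1-\eta)E},\qquad
\|1_{r\le\sup I_i}H'(\nu_0)1_{I_i}\|\le e^{(1-\eta)E}.
\]
The first estimate bounds the blocks $1_{I_j}H(\nu_0)1_{I_i}$ with $j\le i$, including
the diagonal ones. By (\ref{H3}), the second bounds the blocks with $j>i$. Thus
\[
\|1_{r\le r_k}H(\nu_0)\Pi_k\|\le2q^2e^{(1-\eta)E}.
\]
The rest of $X$ is the union of $\{r>R\}$ and the layers $r_j<r\le r_{j-1}$,
$1\le j\le k$. By (\ref{H4}), $\|1_{r>R}H(\nu_0)\Pi_{k+1}\|\le1$. For the $j$-th layer
apply (C) to $H'$, with $\rho=\rho_{j-1}$, $a=r_j$ and $d=4\rho_j$. Since
$3\rho_{j-1}^2\le4\rho_j^2$, this and (\ref{H3}) give
$\|1_{(r_j,r_{j-1}]}H(\nu_0)\Pi_{k+1}\|\le2$. As $k\le C\log(1/\nu_0)$, for $m$ large
\[
\|H(\nu_0)\Pi_{k+1}\|\le2q^2e^{(1-\eta)E}+2k+1\le e^{(1-\eta/2)E}
=e^{\rho_{k+1}^2/\nu_0}.
\]
This completes the induction.

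Given a small $\nu$, let $k$ be the largest index for which $\nu$ is $k$-admissible.
Then $\rho_{k-1}^2\le2m\nu\log(1/\nu)$. The first claim follows from (i), and the
second from (C) with $\rho=\rho_{k-1}$.\proofbox

\sub{5.3.\ Proof of Theorem \ref{local}.}
Let $I=(-R,R/4)$, and let $\phi,\phi'$ be smooth with compact support in $I\times S$.
For every $j$,
\[
\p_\nu^j\bra H(\nu)\phi,\phi'\cet=\bra H(\nu)\phi,(-P_2^*)^j\phi'\cet=O(\nu^{-C}),
\]
with $C$ independent of $j$. So this function of $\nu$ is smooth up to $\nu=0$. Its
value at $0$ defines an operator $J$ whose kernel is a distribution of finite
order on $(I\times S)^2$. In the same way $H'$ defines $J'$.

By (\ref{H3}), the functions $\bra H(\nu)\phi,\phi'\cet$ and $\bra\phi,H'(\nu)\phi'\cet$
have the same Taylor series at $0$. The first two coefficients give $J'=J^*$ and
$P_2J=JP_1$. By (\ref{H2}), $J\phi=\phi$ in $r<0$. The second estimate of
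Proposition \ref{poly}, for $H$ and $H'$, shows that the kernel of $J$ is supported
in $\{r=r'\}$. By \cite[Thm.~2.3.5]{Ho},
\[
J=\sum_{k=0}^{k_0}J_k(r)\,\p_r^k,
\]
where the coefficients $J_k$ act in the variables of $S$ and have uniquely
determined kernels in $\mathcal D'(I\times S\times S)$. The coefficient of
$\p_r^{k_0+1}$ in $P_2J-JP_1$ is $-2\p_rJ_{k_0}$. So $J_{k_0}$ does not depend on $r$. If
$k_0\ge1$, it vanishes for $r<0$ and hence everywhere. Therefore we may take
$k_0=0$, and then $J_0$ is the identity. Thus $P_1=P_2$ on $I\times S$.\proofbox

\section{Determination of the manifold. Proof of Theorems \ref{mainD} and
\ref{mainL}}

We prove the two theorems together and call them the cases (D) and (L). In case
(D) we put $P_j=D_j^2$. We may assume $T<\infty$. We identify $\Sigma_1$ and
$\Sigma_2$, and the bundles over them, by means of $K$.

\sub{6.1.\ Extension across the boundary.}

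\begin{lemma}\label{jets}
In boundary normal coordinates $(r,x')$ and suitable trivializations along the
normal geodesics, the coefficients of the two operators have the same Taylor
series at $\Sigma$.
\end{lemma}

\pf Write $s_k=(t-r)_+^k/k!$. In case (D), parallel transport along the normal
geodesics makes $\gamma(N)$ independent of $r$. The tangential Clifford matrices
interchange $W_+$ and $W_-$. A further gauge transformation, which preserves
$W_\pm$ and is the identity at $r=0$, removes the diagonal terms of order zero.
The equation becomes
\[
(\p_r+\p_t)u_+=A_+(r)u_-,\qquad(\p_r-\p_t)u_-=A_-(r)u_+,
\]
with tangential operators $A_\pm$ of first order. The sets $\cC^\pm(D)$ do not
change if $B^\pm$ is multiplied by a function with values in $[0,1]$ that equals
$1$ outside a compact subset of $\Sigma$. So we may assume $B^\pm=0$ near the
support of a given $f\in C_0^\infty(\Sigma,W_+)$. The forward solution with boundary
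source $fs_0$ has the progressing wave expansion $u\sim\sum a^ks_k$, where
\[
a_+^0=f,\quad a_-^0=0,\quad\p_ra_+^k=A_+a_-^k,\quad
2a_-^{k+1}=\p_ra_-^k-A_-a_+^k,\quad a_+^{k+1}|_{r=0}=0.
\]
After a convolution in $t$, its trace belongs to $\cC^+(D)$. So the data determine
the Taylor coefficients of the trace at $t=+0$, which are
\[
a_-^{k+1}|_{r=0}=-2^{-k-1}(\p_r^kA_-)f+\dots.
\]
The omitted terms contain only $\p_r^jA_\pm$ with $j<k$. The backward data give
the corresponding formula with $A_+$ and $A_-$ interchanged. The claim follows by
induction on $k$.

In case (L), use parallel transport for $\nabla^P$ and multiply by the fourth
root of the ratio of the metric determinants at $(r,x')$ and $(0,x')$. Then
$P=-\p_r^2+A(r)$, and $\nabla_N^P=\p_r+\varkappa$ on $\Sigma$ for a function
$\varkappa$. The solution with Dirichlet data $fs_0$ is $u\sim\sum a^ks_k$, where
$a^0=f$, $2\p_ra^{k+1}=\p_r^2a^k-Aa^k$ and $a^{k+1}|_{r=0}=0$. The Taylor coefficients
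of $\nabla_N^Pu$ at $t=+0$ are $\varkappa f$ and
$\p_ra^{k+1}|_{r=0}=-2^{-k-1}(\p_r^kA)f+\dots$. We conclude as before.\proofbox

Choose a small function $0\le\chi\in C_0^\infty(\Sigma)$ such that
$\Sigma'=\{\chi>0\}$ satisfies $\rad(M_j,\Sigma')<T$ for $j=1,2$. Attach the cap
$\Omega=\{-\chi(x')<r<0\}$ to both manifolds, and call the resulting compact
manifolds $\widetilde M_j$. Extend the first metric, bundle and operator to the cap.
By Lemma \ref{jets} the same extension is smooth for the second operator. In case
(D) the Hermitian metrics extend compatibly with $\gamma$, by averaging, and we
make $B^\pm$ vanish near the cap as in the proof of Lemma \ref{jets}. Every interior
point of $\widetilde M_j$ is joined to $\Omega$ by an interior path of length less
than $T$.

For smooth $\phi$ with compact support in $\widetilde M_j^{\rm int}$ we define
$\cU_j(t)\phi$, $t\in\R$, as follows. In case (D) it is the solution of the Dirac
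equation with initial value $\phi$ and boundary conditions (\ref{bc}). In case (L)
it is the solution of the Dirichlet problem with initial data $(\phi,0)$. In both
cases $\cU_j(t)P_j\phi=P_j\cU_j(t)\phi$. So in the interior the kernel
$\cU_j(t,x,y)$ solves the wave equation for $P_j$ in $x$, and the transposed
equation in $y$. Moreover,
\begin{equation}\label{cap}
\cU_1(t,x,y)=\cU_2(t,x,y)\quad\hbox{for }x,y\in\Omega,\ |t|<2T.
\end{equation}
Indeed, let $\phi$ be supported in $\Omega$, and fix a sign of $t$. By hypothesis
there is a solution on $M_2$, with zero initial data, that has the same Cauchy
data on $\Sigma$ as $\cU_1(t)\phi$. Glued to $\cU_1(t)\phi|_\Omega$, it solves the
problem on $\widetilde M_2$. By uniqueness it equals $\cU_2(t)\phi$.

\sub{6.2.\ Continuation along paths.}
A {\it local equivalence} is a bundle isomorphism $\Phi$ between interior open
subsets of $\widetilde M_1$ and $\widetilde M_2$ with $\Phi P_1=P_2\Phi$. It covers an
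isometry $\psi$ and is parallel. So on a connected set it is determined by its germ
at one point. We use $\Phi$ to pull $\cU_2$ back in one or both variables.

\begin{lemma}\label{ball}
Let $\Phi$ be a local equivalence near $z$ under which $\cU_1=\cU_2$ near $(z,z)$ for
$|t|<t_0$. Let $R<t_0/2$ be less than the injectivity radii of
$\widetilde M_1^{\rm int}$ at $z$ and of $\widetilde M_2^{\rm int}$ at $\psi(z)$. Then
$\Phi$ extends to a local equivalence on the ball $B(z,R)$.
\end{lemma}

\pf Use geodesic polar coordinates at $z$ and $\psi(z)$, identified by $d\psi$.
Trivialize the bundles by radial parallel transport, identify the central fibers
by $\Phi$, and multiply by the fourth root of the metric determinant. Then
$P_j=-\p_r^2+A_j(r)$ on $(0,R)\times S^{n-1}$, and the identification agrees with
$\Phi$ for small $r$. Let $a$ be maximal such that $A_1=A_2$ on $(0,a)$, and suppose
that $a<R$. Theorem \ref{UC}, in both variables, gives $\cU_1=\cU_2$ on $B(z,a)^2$
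for $|t|<t_0-2a$.

Replace $A_j(r)$ by $A_j(\pi(r))$. Here $\pi:\R\to(0,R)$ is smooth, equals $r$ near
$a$, is constant near $\pm\infty$, and satisfies $\pi(r)<a$ for $r<a$. This gives
two model operators that agree for $r<a$. Near $r=a$ and for small $|t|$, their
propagators are $\frac12(\cU_j(t)+\cU_j(-t))$. By finite speed of propagation,
(\ref{data}) holds for a small $T_0$, with $r-a$ in place of $r$. Theorem
\ref{local} contradicts the maximality of $a$.\proofbox

\begin{lemma}\label{path}
Let $\varsigma:[0,l]\to\widetilde M_1^{\rm int}$ be a unit speed path with
$\varsigma(0)\in\Omega$ and $l<T$. The identity of $\Omega$ continues along $\varsigma$
as a local equivalence. Under the continued germ at $\varsigma(s)$, we have
$\cU_1=\cU_2$ near $\{\varsigma(s)\}\times\Omega$ for $|t|<2T-s$, and near
$(\varsigma(s),\varsigma(s))$ for $|t|<2T-2s$.
\end{lemma}

\pf Suppose that the continuation $\Phi_s$ exists for $s<s_0\le l$. For these $s$ the
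two identities follow from (\ref{cap}) and Theorem \ref{UC}, applied along
successive short pieces of the path, first in $x$ and then in $y$. The image path
has unit speed, so it has a limit $x_2\in\widetilde M_2$ as $s\to s_0$. Put
$x_1=\varsigma(s_0)$. Being parallel, $\Phi_s$ has an invertible limit from the
fiber at $x_1$ to the fiber at $x_2$. If $x_2$ is an interior point, Lemma
\ref{ball} applies with a radius independent of $s$ near $s_0$, and continues
$\Phi_s$ beyond $s_0$.

Suppose that $x_2$ lies on the boundary. By the boundary condition, all values
$(\cU_2(t)\phi)(x_2)$, $t>0$, lie in a fixed proper subspace of the fiber. Hence
there is a linear functional $e\ne0$ on the fiber at $x_1$ such that
$v(t,y)=e\,\cU_1(t,x_1,y)$ vanishes for $y\in\Omega$ and $0<t<2T-s_0$. The
distribution $1_{t>0}v$ solves the transposed wave equation for $y\ne x_1$ and all
$t$. Since $n\ge2$, the points $y\ne x_1$ near $x_1$ are joined to $\Omega$ by paths
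of length less than $T$ that avoid $x_1$. By Theorem \ref{UC}, $v$ vanishes in a
punctured neighborhood of $x_1$ for $0<t<T-s_0$. But $v$ itself solves the equation
also at $x_1$. So Theorem \ref{UC} shows that it vanishes near $x_1$ for these $t$.
Letting $t\to0$ gives $e\delta_{x_1}=0$, a contradiction.\proofbox

\sub{6.3.\ Construction of the isomorphism.}
Let two paths as in Lemma \ref{path} end at $x_1$. Let $\Phi,\Phi'$ be the resulting
germs and $x_2,x_2'$ the images of $x_1$. Then
\[
v(t,y)=\Phi^{-1}\cU_2(t,x_2,y)-\Phi'^{-1}\cU_2(t,x_2',y)
\]
solves the transposed wave equation in $\widetilde M_2^{\rm int}\times\R$ and vanishes
for $y\in\Omega$, $|t|\le T$. By Theorem \ref{UC},
$v(0,\cdot)=\Phi^{-1}\delta_{x_2}-\Phi'^{-1}\delta_{x_2'}$ is zero. So $x_2=x_2'$ and
$\Phi=\Phi'$ at $x_1$. The same argument applies at nearby points. Thus the germs
define one map $L$ on $\widetilde M_1^{\rm int}$, which is a local equivalence near
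every point and is the identity on $\Omega$.

Interchanging the two systems gives a map in the opposite direction. The two
compositions are the identity on $\Omega$, and hence everywhere. So $L$ is a bundle
isomorphism over an isometry $M_1^{\rm int}\to M_2^{\rm int}$. The isometry extends
smoothly to the boundary in boundary normal coordinates, and $L$ extends by
parallel transport. Over $\Sigma'$ we have $L=K$. This determines $L$, so $L$ does
not change when $\Sigma'$ is enlarged. Hence $L=K$ over all of $\Sigma$. This proves
Theorem \ref{mainL}.

In case (D), Lemma \ref{path} shows that $L$ intertwines $\cU_1$ and $\cU_2$ near
each point of the diagonal for small $|t|$. Since $\p_t\cU_j(0)=iD_j$, we get
$LD_1=D_2L$. This proves Theorem \ref{mainD}.\proofbox

\section{Forward data. Proof of Corollary \ref{forward}}

In each case we choose $B^-$ so that $\cC^+(D)$ determines $\cC^-(D)$, and then apply
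Theorem \ref{mainD}. By causality it is enough to consider sources with compact
support in time.

\sub{7.1.\ Symmetric operators.}
Take $B^-=(B^+)^*$. Let $u$ be a forward solution with source $f=u_+-B^+u_-$. Let $v$
be a backward solution, shifted in time so that it vanishes near $t=2T$, with
source $f'=v_--B^-v_+$. Green's formula gives
\[
0=\int_0^{2T}\!\!\int_{\p M}\big(\bra u_+,v_+\cet-\bra u_-,v_-\cet\big)
=\int_0^{2T}\!\!\int_\Sigma\big(\bra f,v_+\cet-\bra u_-,f'\cet\big).
\]
So the backward response $f'\mapsto v_+|_\Sigma$ is the adjoint of the forward
response $f\mapsto u_-|_\Sigma$. Furthermore, $LD_1=D_2L$ implies $D_1L^*=L^*D_2$.
Thus $L^*L$ commutes with $D_1^2$ and is parallel. It is the identity on $\Sigma$, so
$L$ is unitary.

\sub{7.2.\ Operators with chirality.}
The operator $F$ interchanges $W_+$ and $W_-$. Take $B^-=FB^+F$. Then
$u(t)\mapsto Fu(-t)$ maps $\cC^+(D)$ onto $\cC^-(D)$. The endomorphism
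$F_1L^{-1}F_2L$ commutes with $D_1$ and is the identity on $\Sigma$, so it is the
identity.

\sub{7.3.\ Infinite time.}
If $\Sigma=\p M$, take $B^\pm=0$. This boundary condition is elliptic \cite{HMR}. In
the other alternative take $B^-=(B^+)^{-1}$. In both cases the problem
\[
(D-\lambda)u=0,\qquad u_+-B^+u_-=f\in C_0^\infty(\Sigma,W_+)
\]
is elliptic. By the energy estimate it is uniquely solvable for $\im\lambda\ll0$, so
its solution is meromorphic in $\lambda\in\C$. For $\im\lambda\ll0$, the map
$f\mapsto u|_\Sigma$ is obtained from $\cC^+(D)$ by the Laplace transform. Hence
$\cC^+(D)$ determines this map for all $\lambda$ outside a discrete set.

For $\im\lambda\gg0$, the Laplace transforms of backward solutions solve
$(D-\lambda)u=0$ and satisfy $u_+=B^+u_-$ outside a compact subset of $\Sigma$. Their
traces on $\Sigma$ therefore lie in the range of the above map. By the backward
energy estimate, there is only one element of this range with a given value of
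$u_--B^-u_+$. Inverting the Laplace transform, we obtain $\cC^-(D)$.\proofbox

\section{Dirac-type operator in $\R^3$}

Let $M\subset\R^3$ be a smooth bounded domain and $V=M\times\C^4$. With the standard
Dirac matrices $\alpha_0,\dots,\alpha_3$, consider
\[
D=\sum_{k=1}^3\alpha_k(i\p_k-a_k)+q\alpha_0+v.
\]
The magnetic potential ${\bf a}=\sum a_kdx^k$, the mass term $q$ and the electric
potential $v$ are smooth and may be complex. The setting of \cite[Section 10]{KL}
requires real coefficients and $v=0$.

\begin{theorem}
Let two such operators on $M$ satisfy the hypotheses of Theorem \ref{mainD} or
Corollary \ref{forward}, with $K$ the identity over $\Sigma$. Then $v_1=v_2$, $q_1=q_2$
and ${\bf a}_2-{\bf a}_1=i\chi^{-1}d\chi$ for a smooth nowhere vanishing function
$\chi$ with $\chi|_\Sigma=1$.
\end{theorem}

\pf The isometry $\psi$ fixes $\Sigma$ and its interior normal, so it is the identity.
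The matrix function $L$ commutes with $\alpha_1,\alpha_2,\alpha_3$. Hence it acts by
scalars $\chi_\pm$ on the two eigenspaces of $\gamma_5=-i\alpha_1\alpha_2\alpha_3$. The
part of the identity $LD_1=D_2L$ that commutes with $\gamma_5$ gives $v_1=v_2$ and
${\bf a}_2-{\bf a}_1=i\chi_\pm^{-1}d\chi_\pm$ for both signs. So $\chi_+/\chi_-$ is
constant, and it equals $1$ on $\Sigma$. Thus $L$ is scalar, and the remaining part
of the identity gives $q_1=q_2$.\proofbox

\begin{thebibliography}{99}
\bibitem{AB} S.~Avdonin, M.~Belishev, Boundary control and dynamical inverse problem
for nonselfadjoint Sturm--Liouville operator (BC-method), Control Cybernet. 25
(1996), 429--440.
\bibitem{BLR} C.~Bardos, G.~Lebeau, J.~Rauch, Sharp sufficient conditions for the
observation, control, and stabilization of waves from the boundary, SIAM J.
Control Optim. 30 (1992), 1024--1065.
\bibitem{Be} M.~Belishev, An approach to multidimensional inverse problems for the
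wave equation, Dokl. Akad. Nauk SSSR 297 (1987), 524--527.
\bibitem{BK} M.~Belishev, Y.~Kurylev, To the reconstruction of a Riemannian manifold
via its spectral data (BC-method), Comm. PDE 17 (1992), 767--804.
\bibitem{BGV} N.~Berline, E.~Getzler, M.~Vergne, {\it Heat Kernels and Dirac
Operators}, Springer, 1992.
\bibitem{EINT} M.~Eller, V.~Isakov, G.~Nakamura, D.~Tataru, Uniqueness and stability
in the Cauchy problem for Maxwell and elasticity systems, Stud. Math. Appl. 31,
North-Holland, 2002, 329--349.
\bibitem{EKPV} L.~Escauriaza, C.~Kenig, G.~Ponce, L.~Vega, The sharp Hardy uncertainty
principle for Schr\"odinger evolutions, Duke Math. J. 155 (2010), 163--187.
\bibitem{Es} G.~Eskin, Inverse hyperbolic problems with time-dependent coefficients,
Comm. PDE 32 (2007), 1737--1758.
\bibitem{HMR} O.~Hijazi, S.~Montiel, A.~Rold\'an, Eigenvalue boundary problems for the
Dirac operator, Comm. Math. Phys. 231 (2002), 375--390.
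\bibitem{Ho} L.~H\"ormander, {\it The Analysis of Linear Partial Differential
Operators I}, Springer, 1983.
\bibitem{KKL} A.~Katchalov, Y.~Kurylev, M.~Lassas, {\it Inverse Boundary Spectral
Problems}, Chapman \& Hall/CRC, 2001.
\bibitem{KKLO} Y.~Kian, Y.~Kurylev, M.~Lassas, L.~Oksanen, Hyperbolic inverse problem
with data on disjoint sets, arXiv:1602.03626.
\bibitem{KL97} Y.~Kurylev, M.~Lassas, The multidimensional Gel'fand inverse problem
for non-self-adjoint operators, Inverse Problems 13 (1997), 1495--1501.
\bibitem{KL00} Y.~Kurylev, M.~Lassas, Gelf'and inverse problem for a quadratic
operator pencil, J. Funct. Anal. 176 (2000), 247--263.
\bibitem{KL} Y.~Kurylev, M.~Lassas, Inverse problems and index formulae for Dirac
operators, Adv. Math. 221 (2009), 170--216. Numbering as in arXiv:math/0501049.
\bibitem{KOP} Y.~Kurylev, L.~Oksanen, G.~Paternain, Inverse problems for the
connection Laplacian, J. Differential Geom. 110 (2018), 457--494.
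\bibitem{LU} M.~Lassas, G.~Uhlmann, On determining a Riemannian manifold from the
Dirichlet-to-Neumann map, Ann. Sci. \'Ecole Norm. Sup. 34 (2001), 771--787.
\bibitem{LL} C.~Laurent, M.~L\'eautaud, Quantitative unique continuation for operators
with partially analytic coefficients. Application to approximate control for waves,
J. Eur. Math. Soc. 21 (2019), 957--1069.
\bibitem{LP} P.~Lax, R.~Phillips, Local boundary conditions for dissipative symmetric
linear differential operators, Comm. Pure Appl. Math. 13 (1960), 427--455.
\bibitem{O1} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one
boundary patch, preprint, 2026, github.com/openai/math.
\bibitem{O2} OpenAI, Determination of a metric and a unitary connection from one
boundary patch, preprint, 2026, github.com/openai/math.
\bibitem{QU} H.~Quan, G.~Uhlmann, The Calder\'on problem for the fractional Dirac
operator, arXiv:2204.00965.
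\bibitem{RM} J.~Rauch, F.~Massey, Differentiability of solutions to hyperbolic
initial-boundary value problems, Trans. Amer. Math. Soc. 189 (1974), 303--318.
\bibitem{Ro} L.~Robbiano, Fonction de co\^ut et contr\^ole des solutions des
\'equations hyperboliques, Asymptotic Anal. 10 (1995), 95--115.
\bibitem{Ta} D.~Tataru, Unique continuation for solutions to PDE's; between
H\"ormander's theorem and Holmgren's theorem, Comm. PDE 20 (1995), 855--884.
\bibitem{Va} C.~Valero, The Calder\'on problem for harmonic spinors, arXiv:2610.03116.
\end{thebibliography}

\end{document}
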